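\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,url}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{remark}[prop]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\SP}{\operatorname{Sp}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\G{{\mathcal G}}
\def\HH{{\mathbf H}}

\title[Abelian surfaces of prime conductor]
{On Serre's uniformity problem for abelian surfaces of prime conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Serre's uniformity problem, in its strong adelic form, for
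abelian surfaces over $\Q$ of prime conductor: the image of Galois has
index bounded by an absolute constant. The $\ell$-adic representation
is surjective for every $\ell\ge17$ except possibly $19$, while each
$\ell\le13$ is known to be exceptional for some such surface. For an
arbitrary semistable abelian surface over $\Q$, we bound the index of
the image in terms of the index of its linear span. We also prove a
uniform $\ell$-adic open image theorem for abelian varieties of prime
conductor in every dimension, when $\ell\le19$. All the results are
unconditional; in particular the varieties are not assumed to be
modular.
\end{abstract}

\maketitle

\section*{Introduction}

The action of Galois on the torsion points of an abelian variety is
usually almost as large as the Weil pairing allows. For elliptic curves
and abelian surfaces with geometric endomorphism ring $\Z$, Serre proved
that the image has finite index in the adelic group of symplectic
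similitudes (\cite{Serre72}, \cite{SerreIV}). The uniformity problem asks
whether this index can be bounded independently of the variety. Its weak
form asks only for a bound on the primes $\ell$ at which the
representation is not surjective. For semistable elliptic curves over
$\Q$ such a bound follows from work of Serre and Mazur. The purpose of
this article is to solve the problem, in the strong form, for abelian
surfaces over $\Q$ of prime conductor.

The earlier results for abelian surfaces known to us are of two kinds.
Those of the first kind depend on the surface. Dieulefait
\cite{Dieulefait} showed how to find the exceptional primes of a given
surface, and his method was made into a complete algorithm in
\cite{BBK}. Lombardo \cite{Lombardo} bounded these primes in terms of the
Faltings height. Hall \cite{Hall}, and Anni, Lemos and Siksek \cite{ALS},
treat higher dimensions when the image contains a transvection. The
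second kind is the theorem of Cadoret and Tamagawa \cite{CT}, which is
uniform, but concerns one prime $\ell$ and a family parametrized by a
curve. Our bound involves all primes at once, and is not restricted to a
curve in the moduli space.

The main result is Theorem~\ref{thm:main}. The strategy is to bound first
the \emph{algebra} spanned by the image of Galois, and then to pass from
the algebra to the group. Let $A$ have prime conductor $p$. The
ramification at $p$ is carried by a single line in the Tate module, so
that any finite Galois quotient in which this line vanishes comes from a
finite flat group scheme over $\Z$. This is the principle by which Serre
\cite{Serre87} and Mestre and Oesterl\'e \cite{MO} bounded the
discriminant of an elliptic curve of prime conductor. For $\ell\le19$ the
simple group schemes over $\Z$ are known, and a count of points in the
manner of Fontaine \cite{Fontaine} and Schoof \cite{Schoof} bounds the
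algebra. For larger $\ell$ we only meet constituents of dimension $1$ and
$2$, and Serre's modularity conjecture is enough.

The passage from the algebra to the group is classical in spirit when
$\ell$ is large, and there we follow \cite{Dieulefait}. The difficulty
lies with the small primes. The image modulo $\ell$ can then really be
small, and we must exclude a sequence of surfaces which look non-generic
modulo higher and higher powers of $\ell$. We do this by taking a limit of
the Galois images. Since the bad primes vary, the limit group need not be
the image of any representation of $\Gal(\overline\Q/\Q)$. It does however
carry a semistable representation of the decomposition group at $\ell$,
and its finite quotients are Galois groups over $\Q$. These two facts
force its Zariski closure to be connected, and then to contain the
symplectic group. This argument (Theorem~\ref{thm:limit}) is the main new
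ingredient. It needs no hypothesis on the number of bad primes, and gives
a uniform result for all semistable surfaces
(Theorem~\ref{thm:semistable}).

We should be clear about what is not proved. The uniformity problem for
surfaces of arbitrary conductor remains open. Our bound for the
exceptional primes is explicit, but our bound for the index is not. In
dimension greater than $2$ we only treat the primes $\ell\le19$
(Theorem~\ref{thm:alldim}). Many surfaces of prime conductor are known
(see \cite{BK} and \cite{lmfdb}) and we expect there to be infinitely
many, but we do not prove this.

The first section collects the facts about finite flat group schemes
which we need. The second section states the results on varieties of prime
conductor, and deduces them from the later sections. The third and fourth
sections treat small and large primes respectively. The last section
contains the limit argument.

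\subsection*{Notation and terminology.}
Throughout, $A$ is an abelian variety over $\Q$ of dimension $g\ge1$, with
Tate modules $T_\ell$ and $T=\prod_\ell T_\ell$. We write
$G_\ell\subset\GL(T_\ell)$ and $G\subset\GL(T)$ for the images of
$\Gal(\overline\Q/\Q)$. If $H$ is a profinite group, $H'$ is the closure of
its commutator subgroup. The mod-$\ell$ cyclotomic character is denoted by
$\omega$. Group schemes are commutative.

We fix a polarization of $A$, not necessarily principal, and divide its
Weil pairing on $T_\ell$ by the largest possible power of $\ell$. The
resulting form defines groups $\SP(T_\ell)\subset\GSp(T_\ell)$, with
products $\SP(T)\subset\GSp(T)$. If $A[\ell]$ is irreducible then the form
is perfect, and $\GSp(T_\ell)\cong\GSp_{2g}(\Z_\ell)$. Since the
cyclotomic character is surjective,
\begin{equation}\label{eq:index}
[\GSp(T):G]\le[\SP(T):G'].
\end{equation}

Let $R_\ell\subset\End(T_\ell)$ be the $\Z_\ell$-span of $G_\ell$. We
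measure the algebra and the group by
\begin{align*}
r_\ell(A)&=\inf\{n\ge0:\ \ell^n\End(T_\ell)\subset R_\ell\},\\
s_\ell(A)&=\inf\{n\ge0:\ G_\ell'\text{ contains every }
\gamma\in\SP(T_\ell)\text{ with }\gamma\equiv1\bmod\ell^n\},
\end{align*}
and set $r(A)=\prod_\ell\ell^{r_\ell(A)}$. Infinite values are allowed. By
Burnside's theorem and Nakayama's lemma, $r_\ell(A)=0$ if and only if
$A[\ell]$ is absolutely irreducible.

\section{Finite flat group schemes over $\Z$}

A finite Galois module $M$ of $\ell$-power order is \emph{finite at} a
prime $q$ if it extends to a finite flat group scheme over $\Z_q$. For
$q\ne\ell$ this means that $M$ is unramified at $q$. The property passes
to subquotients, direct sums and Cartier duals. If $M$ is finite at every
prime, then it extends to a finite flat group scheme over $\Z$.

It is an open question, going back to Tate, whether $\Z/\ell\Z$ and
$\mu_\ell$ are the only simple finite flat group schemes over $\Z$. We use
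two partial answers. The first is due to Abrashkin \cite{Abrashkin} and
Fontaine \cite{Fontaine} for $\ell\le17$, and to Demb\'el\'e and Schoof
\cite{DS} for $\ell=19$.

\begin{thm}\label{thm:simple}
Let $\ell\le19$. Every simple finite flat group scheme over $\Z$ of
$\ell$-power order is isomorphic to $\Z/\ell\Z$ or to $\mu_\ell$.
\end{thm}

The second is the case of level $1$ and weight $2$ of Serre's conjecture
\cite{Serre87}, proved by Khare and Wintenberger \cite{KW}.

\begin{thm}\label{thm:KW}
Let $k$ be a finite field of odd characteristic $\ell$. There is no
absolutely irreducible representation
$\Gal(\overline\Q/\Q)\to\GL_2(k)$ which has determinant $\omega$ and is
finite at every prime.
\end{thm}

The following consequence of Theorem~\ref{thm:simple} is standard (see
\cite{Fontaine}, \cite{Schoof}). We recall the proof, so that it is clear
that $\ell=2$ and $\ell=19$ are covered.

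\begin{coro}\label{coro:filtration}
Let $\ell\le19$, and let $M$ be a Galois module of $\ell$-power order
which is finite at every prime. Then $M$ has a submodule $M_1$ such that
Galois acts on $M_1$ by the cyclotomic character, and trivially on
$M/M_1$.
\end{coro}

\begin{proof}
We first show that every extension $0\to\Z/\ell\Z\to\G\to\mu_\ell\to0$
over $\Z$ splits. Over $\Z_\ell$ it is split by the identity component
$\G^0$. Hence $\G$ is killed by $\ell$, and its points generate an abelian
extension of $\Q(\zeta_\ell)$ which is unramified at all finite primes.
This extension is trivial, as $\Q(\zeta_\ell)$ has narrow class number $1$.
So Galois acts through $\Gal(\Q(\zeta_\ell)/\Q)$, which is its own
decomposition group at $\ell$. The points of $\G^0$ therefore form a Galois
submodule, whose closure in $\G$ splits the extension.

Now extend $M$ to a finite flat group scheme over $\Z$. By
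Theorem~\ref{thm:simple} and the previous paragraph, it has a closed flat
subgroup filtered by copies of $\mu_\ell$, with quotient filtered by
copies of $\Z/\ell\Z$. The quotient and the Cartier dual of the subgroup
are \'etale over $\Z$, hence constant by Minkowski's theorem.
\end{proof}

We also need two facts about semistable reduction. Suppose first that $A$
has prime conductor $p$. Then $A$ is semistable at $p$, with toric rank
$1$. By Grothendieck's orthogonality theorem and his description of the
group of components \cite[\S\S2, 5, 11]{SGA7}, we have the following.

\begin{lemma}\label{lemma:toric}
Let $A$ have prime conductor $p$, and let $\ell$ be any prime. Fix a
decomposition group at $p$.
\begin{enumerate}
\item There is a primitive vector $u\in T_\ell$ such that the
decomposition group preserves $\Z_\ell u$, and $T_\ell/\Z_\ell u$ is the
Tate module of an $\ell$-divisible group over $\Z_p$.
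\item If $\ell\ne p$, the image of inertia is topologically generated by
a transvection
\[
x\longmapsto x+\ell^c\psi(x)u,
\]
where $\psi$ is a primitive linear form on $T_\ell$, and $\ell^c$ is the
$\ell$-part of the order of the geometric component group of $A$ at $p$.
\end{enumerate}
\end{lemma}

Note that $p\ne2,3$, by \cite[Theorem 1.1]{Schoof}.

For the second fact we identify, as in \cite[\S1.7]{Serre72}, the
$\overline\F_\ell$-valued characters of inertia at $\ell$ with the
elements of $\Q/\Z$ of order prime to $\ell$. The fundamental characters
of level $n$ correspond to $\ell^i/(\ell^n-1)$, and $\omega$ corresponds to
$1/(\ell-1)$. The \emph{invariants} of a mod-$\ell$ Galois representation
are the elements corresponding to the constituents of its restriction to
inertia. They are permuted by multiplication by $\ell$.

\begin{lemma}\label{lemma:invariants}
If $A$ is semistable at an odd prime $\ell$, the invariants of $A[\ell]$
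lie in the interval $[0,1/(\ell-1)]$.
\end{lemma}

\begin{proof}
Locally at $\ell$, the module $A[\ell]$ is an extension of an unramified
module by one which is finite at $\ell$. By Raynaud's theorem
\cite[Corollaire 3.4.4]{Raynaud}, each invariant has the form
$\sum_{i<n}a_i\ell^i/(\ell^n-1)$ with $a_i\in\{0,1\}$.
\end{proof}

\section{Galois images of abelian varieties of prime conductor}

Our model is the following theorem of Serre and Mazur (see
\cite[Theorem 4]{Mazur}).

\begin{thm}
If $E/\Q$ is a semistable elliptic curve, then
$G_\ell=\GL_2(\Z_\ell)$ for every prime $\ell\ge11$.
\end{thm}

For surfaces of prime conductor we prove an analogue of this, together
with a bound which includes the remaining primes.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that every abelian surface $A/\Q$
of prime conductor satisfies
\[
[\GSp(T):G]\le C.
\]
Moreover $G_\ell=\GSp_4(\Z_\ell)$ for every prime $\ell\ge17$, except
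possibly when $\ell=\#A(\F_2)=19$.
\end{thm}

\begin{proof}
Let $p$ be the conductor. If $\ell\ge17$, and we are not in the excluded
case, then $A[\ell]$ is absolutely irreducible by
Proposition~\ref{prop:irreducible}. Proposition~\ref{prop:surjective} then
gives the second assertion.

By Theorem~\ref{thm:semistable}, the first assertion will follow once we
know that $r(A)$ is bounded. We have just seen that $r_\ell(A)=0$ for
$\ell>19$. For $\ell\le19$ and $\ell\ne p$, Proposition~\ref{prop:algebra}
bounds $r_\ell(A)$ independently of $A$.

There remains the case $\ell=p\le19$. By Faltings' theorems
\cite{Faltings} this concerns only finitely many surfaces, and $r_p(A)$ is
finite provided that $\End_\Q(A)=\Z$. Now $A$ is simple, since no non-zero
abelian variety over $\Q$ has conductor $1$ (\cite{Abrashkin},
\cite{Fontaine}). So $\End_\Q(A)\otimes\Q$ is a division algebra. It acts
on the rational character group of the toric part of the reduction at $p$,
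which has dimension $1$; hence it is $\Q$.
\end{proof}

\begin{remark}
No prime $\ell\le13$ can be added to the second assertion. The tables
\cite{BK}, \cite{lmfdb} contain Jacobians of conductors $277$, $349$,
$353$, $389$ and $461$ with rational points of orders $15$, $13$, $11$,
$10$ and $7$ respectively. We do not know whether the exception at $19$
occurs.
\end{remark}

The proof also gives a uniform isogeny theorem.

\begin{coro}
There is an absolute constant $r$ such that any two isogenous abelian
surfaces over $\Q$ of prime conductor are related by an isogeny whose
kernel is killed by $r$. In particular their isogeny classes have bounded
size.
\end{coro}

\begin{proof}
Choose an isogeny from $A$ to the second surface whose kernel contains no
$A[\ell]$. The $\ell$-part of the kernel is $L/T_\ell$, for a Galois-stable
lattice $L$ which does not contain $\ell^{-1}T_\ell$. If $\ell^{-n}v\in L$
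with $v\in T_\ell$ primitive, then
$L\supset R_\ell\,\ell^{-n}v\supset\ell^{r_\ell(A)-n}T_\ell$, so
$n\le r_\ell(A)$. Thus the kernel is killed by $r(A)$, which is bounded.
\end{proof}

At the small primes the restriction to surfaces is unnecessary.

\begin{thm}\label{thm:alldim}
For each $g$ there is a constant $C(g)$ with the following property. Let
$A/\Q$ be an abelian variety of dimension $g$ and prime conductor $p$, and
let $\ell\le19$ be a prime different from $p$. Then
$[\GSp(T_\ell):G_\ell]\le C(g)$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:algebra}, $r_\ell(A)$ is bounded in terms of $g$,
and the transvection of Lemma~\ref{lemma:toric} is non-trivial modulo
$\ell^3$. Theorem~\ref{thm:limit} then bounds $s_\ell(A)$, and the
multiplier of $G_\ell$ is surjective.
\end{proof}

\section{The algebra spanned by Galois at small primes}

In this section $A$ has prime conductor $p$ and any dimension $g$, and
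$\ell\le19$ is a prime different from $p$. Put $q=2$ if $\ell$ is odd and
$q=3$ if $\ell=2$. Let $\ell^a$ be the $\ell$-part of $\#A(\F_q)$. By Weil's
bound,
\begin{equation}\label{eq:weil}
\ell^a\le(1+\sqrt q)^{2g}.
\end{equation}

\begin{prop}\label{prop:algebra}
We have $r_\ell(A)\le4a$. The integer $c$ of Lemma~\ref{lemma:toric}
satisfies $\ell^c\le5$.
\end{prop}

The proof rests on a bound for the unramified subquotients of the Tate
module.

\begin{lemma}\label{lemma:lattices}
Let $L_0\subset L$ be Galois-stable lattices in $T_\ell\otimes\Q_\ell$. If
$L/L_0$ is unramified at $p$, then $[L:L_0]$ divides $\ell^{2a}$.
\end{lemma}

\begin{proof}
The module $L/L_0$ is isomorphic to a subquotient of some $A[\ell^n]$, so
it is finite at every prime other than $p$. It is finite at $p$ by
hypothesis. By Corollary~\ref{coro:filtration} there is a stable lattice
$L_1$ between $L_0$ and $L$ such that a Frobenius element $F$ at $q$
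satisfies
\[
(F-1)L\subset L_1,\qquad (F-q)L_1\subset L_0.
\]
Let $P$ be the characteristic polynomial of $F$. Then $[L:L_1]$ divides
$P(1)=\#A(\F_q)$, and $[L_1:L_0]$ divides $P(q)=q^gP(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:algebra}]
The module $T_\ell/\ell^cT_\ell$ is unramified at $p$, so $2gc\le2a$. By
\eqref{eq:weil} we get $\ell^c\le(1+\sqrt q)^2$, which is less than $6$ for
odd $\ell$ and less than $8$ for $\ell=2$. Hence $\ell^c\le5$.

Let $M=R_\ell\,\ell^cu$. For every $n$, the module
$T_\ell/(M+\ell^nT_\ell)$ is unramified at $p$, and so is killed by
$\ell^{2a}$. Hence $M\supset\ell^{2a}T_\ell$.

In the same way, let $M^*=\psi R_\ell$, a Galois submodule of the dual
lattice $T_\ell^*$. The quotient $T_\ell^*/M^*$ is unramified at $p$. The
Weil pairing identifies $T_\ell^*(1)$ with a stable lattice in
$T_\ell\otimes\Q_\ell$, so Lemma~\ref{lemma:lattices} gives
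$M^*\supset\ell^{2a}T_\ell^*$.

Identify $\End(T_\ell)$ with $T_\ell\otimes T_\ell^*$. The algebra $R_\ell$
contains $\ell^cu\otimes\psi$ by Lemma~\ref{lemma:toric}. Multiplying on
both sides by elements of $R_\ell$, we see that it contains
$M\otimes M^*$, and hence $\ell^{4a}\End(T_\ell)$.
\end{proof}

\begin{remark}
The bound $\ell^c\le5$ does not depend on $g$. For $g=1$ it holds for
every $\ell$, by the theorem of Mestre and Oesterl\'e \cite{MO}, and it is
attained by $X_0(11)$.
\end{remark}

\section{Residual images of surfaces at large primes}

In this section $g=2$ and $\ell\ge17$. Both propositions follow the method
of Dieulefait \cite{Dieulefait} (see also \cite{BK} and \cite{BBK}). We give
the proofs because we need bounds which do not depend on $A$, and which
remain valid when $\ell$ divides the conductor.

\begin{prop}\label{prop:irreducible}
Let $A/\Q$ be an abelian surface of prime conductor $p$, and let
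$\ell\ge17$. Then $A[\ell]$ is absolutely irreducible, unless
$\ell=\#A(\F_2)=19$.
\end{prop}

\begin{proof}
Choose a finite field $k$ such that the constituents of
$V=A[\ell]\otimes k$ are absolutely irreducible, and suppose that $V$ is
reducible. There are two cases.

\medskip
\noindent$\bullet$ {\bf Two constituents of dimension $2$.}
Write $0\to W_1\to V\to W_2\to0$, and let $U\subset V$ be the line spanned
by the vector $u$ of Lemma~\ref{lemma:toric}. As modules for the
decomposition group at $p$, either $W_2$ is a quotient of $V/U$ (if
$U\subset W_1$), or $W_1$ embeds in $V/U$. So one of the two constituents,
say $W$, is finite at $p$, and hence at every prime. This applies equally
when $\ell=p$.

The character $\det W$ is unramified outside $\ell$, so it is a power of
$\omega$. By Lemma~\ref{lemma:invariants} it is $1$, $\omega$ or
$\omega^2$. Theorem~\ref{thm:KW} excludes $\omega$. If $\det W=1$ then both
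invariants of $W$ vanish. The finite flat model of $W$ over $\Z_\ell$ is
then \'etale, by Raynaud's uniqueness theorem
\cite[Th\'eor\`eme 3.3.3]{Raynaud} applied to its simple factors. Thus $W$ is
everywhere unramified, hence trivial, which is absurd. If
$\det W=\omega^2$, the same argument applies to the Cartier dual of $W$. So
this case does not occur.

\medskip
\noindent$\bullet$ {\bf A constituent of dimension $1$.}
Such a character is unramified outside $\ell$, since inertia acts
unipotently there. By Lemma~\ref{lemma:invariants} it is $1$ or $\omega$.
Hence the characteristic polynomial $P$ of Frobenius at $2$ vanishes modulo
$\ell$ at $1$ or at $2$. As $P(2)=4P(1)$, we find that $\ell$ divides
$P(1)=\#A(\F_2)$.

Write $P(X)=(X^2+\beta_1X+2)(X^2+\beta_2X+2)$ with $\beta_i$ real and
$|\beta_i|\le2\sqrt2$. The integers $t=\beta_1+\beta_2$ and
$n=\beta_1\beta_2$ satisfy
\[
|t|\le5,\qquad 2\sqrt2\,t-8\le n\le t^2/4,\qquad P(1)=9+3t+n.
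\]
If $t\le2$ then $P(1)\le(3+t/2)^2\le16$. If $t=3$ then $P(1)$ is $19$ or
$20$. If $t=4$ then $P(1)=25$. For $t=5$ there is no possible $n$. Since
$\ell\ge17$, we conclude that $\ell=P(1)=19$.
\end{proof}

For the next proposition we use the classification of subgroups of
$\GSp_4(\F_\ell)$, which goes back to Mitchell \cite{Mitchell} (see also
\cite{BHR}, \cite{BBK}). For $\ell\ge11$, an absolutely irreducible
subgroup with surjective multiplier either contains $\SP_4(\F_\ell)$, or
has one of the following properties:
\begin{enumerate}
\item it has a subgroup of index $2$ which is not absolutely irreducible;
\item its projective image lies in $\PGL_2(\overline\F_\ell)$, acting
through $\Sym^3$;
\item its projective image lies in $S_6$, or in an extension of $S_5$ by
$(\Z/2\Z)^4$.
\end{enumerate}

\begin{prop}\label{prop:surjective}
Let $A/\Q$ be a semistable abelian surface and let $\ell\ge17$. If
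$A[\ell]$ is absolutely irreducible, then $G_\ell'=\SP_4(\Z_\ell)$ and
$G_\ell=\GSp_4(\Z_\ell)$.
\end{prop}

\begin{proof}
Put $\delta=1/(\ell-1)$. The four invariants of $A[\ell]$ lie in
$[0,\delta]$, and by the Weil pairing they are permuted by
$x\mapsto\delta-x$. They are not all equal, for their common value would be
$\delta/2$, which is not fixed by multiplication by $\ell$ in $\Q/\Z$. We
now exclude the three possibilities above.

In case (1) we have $A[\ell]\otimes\varepsilon\cong A[\ell]$ for a
non-trivial quadratic character $\varepsilon$ of the residual image. Away
from $\ell$, inertia acts through an $\ell$-group, so $\varepsilon$ is
unramified there. It is therefore ramified at $\ell$, with invariant $1/2$.
But $[0,\delta]$ does not contain two elements which differ by $1/2$.

In case (2) the image of inertia at $\ell$ lies in a Borel subgroup of
$\PGL_2$. So the invariants have the form $x$, $x+d$, $x+2d$, $x+3d$, where
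$0$ and $\pm d$ are the invariants of the adjoint representation of
$\PGL_2$. We may take $0<|d|\le\delta/3$. Multiplication by $\ell$ permutes
$\pm d$ modulo $\Z$, which is impossible since $0<(\ell\pm1)|d|<1$.

In case (3) every element of the projective image has order at most $12$.
However, the difference of two distinct invariants has order at least
$\ell-1\ge16$ in $\Q/\Z$, and defines a character of the projective image
of inertia.

So the residual image contains the perfect group $\SP_4(\F_\ell)$, and
$G_\ell'$ maps onto it. For $\ell\ge5$, no proper closed subgroup of
$\SP_4(\Z_\ell)$ does so (\cite[no.~137, Lemme 1]{SerreIV}). The last
assertion follows because the multiplier is surjective.
\end{proof}

\section{On limits of semistable Galois images}

We now pass from the algebra to the group at a fixed prime $\ell$. This
prime is arbitrary: it may be $2$, and it may divide the conductor.

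\begin{thm}\label{thm:limit}
Fix $g$, a prime $\ell$ and an integer $n\ge0$. Then $s_\ell(A)$ is bounded
as $A$ runs over the semistable abelian varieties over $\Q$ of dimension
$g$ with $r_\ell(A)\le n$ which satisfy one of the following:
\begin{enumerate}
\item $g=2$;
\item $G_\ell$ contains a transvection which is non-trivial modulo
$\ell^n$.
\end{enumerate}
\end{thm}

We need a theorem of Liu \cite{Liu}, conjectured by Fontaine. We normalize
Hodge--Tate weights so that the cyclotomic character has weight $1$.

\begin{thm}[Liu]\label{thm:Liu}
Let $\Lambda$ be a free $\Z_\ell$-module of finite rank with a continuous
action of $\Gal(\overline\Q_\ell/\Q_\ell)$. Suppose that each
$\Lambda/\ell^k\Lambda$ is isomorphic to the quotient of two stable
lattices in a semistable representation with Hodge--Tate weights in
$\{0,1\}$. Then $\Lambda\otimes\Q_\ell$ is semistable, with Hodge--Tate
weights in $\{0,1\}$.
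\end{thm}

For a single semistable variety, it is known that the component group of
the $\ell$-adic monodromy group cuts out an unramified extension (see
\cite{SZ}). The second step below shows that this survives in the limit.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Suppose that $A_i$ is a sequence of such varieties with
$s_\ell(A_i)\to\infty$, infinite values being allowed. We may assume that
they all satisfy (1) or all satisfy (2). Identify each Tate module with
$\Lambda=\Z_\ell^{2g}$, and put $V=\Lambda\otimes\Q_\ell$. Let $\rho_i$ be
the Galois representation, $\Gamma_i$ its image, $e_i$ the alternating form
and, in case (2), $\tau_i$ the given transvection.

\medskip
\noindent$\bullet$ {\bf The limit.}
Modulo $\ell^k$ there are finitely many possibilities for $\Gamma_i$, $e_i$
and $\tau_i$. The same is true of the restriction of $\rho_i$ to
$\Gal(\overline\Q_\ell/\Q_\ell)$, because $\Q_\ell$ has finitely many
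extensions of each degree. After passing to a subsequence, we may assume
for each $k$ that all these data modulo $\ell^k$ are independent of
$i\ge k$. In the limit we obtain a closed subgroup
$\Gamma\subset\GL(\Lambda)$, a non-zero alternating form $e$ which $\Gamma$
preserves up to scalars, a continuous homomorphism
\[
\rho:\Gal(\overline\Q_\ell/\Q_\ell)\longrightarrow\Gamma,
\]
and in case (2) a transvection $\tau\in\Gamma$ with $\tau\ne1$.

The spans of $\Gamma$ and $\Gamma_i$ agree modulo $\ell^{n+1}$ for $i>n$.
By Nakayama's lemma the span of $\Gamma$ contains $\ell^n\End(\Lambda)$. So
$\Gamma$ is absolutely irreducible on $V$, and $e$ is non-degenerate. Each
$\rho_i$ is semistable at $\ell$ with weights in $\{0,1\}$, and by
Theorem~\ref{thm:Liu} so is $\rho$. As $\det\rho$ is the $g$th power of the
cyclotomic character, both weights have multiplicity $g$. Let
$\HH\subset\GSp(V,e)$ be the Zariski closure of $\Gamma$.

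\medskip
\noindent$\bullet$ {\bf The group $\HH$ is connected.}
Let $\pi$ be its group of components. The map $\varphi:\Gamma\to\pi$ is
surjective, and its kernel is closed of finite index, hence open. So
$\varphi$ factors through the reduction of $\Gamma$ modulo some $\ell^k$.
For $i\ge k$ it therefore defines a surjection $\varphi_i:\Gamma_i\to\pi$,
and $\varphi_i\circ\rho_i$ cuts out a Galois extension $K_i/\Q$ with group
$\pi$.

We claim that for large $i$ the map $\varphi_i$ kills every unipotent
element of $\Gamma_i$. Otherwise we could choose, for infinitely many $i$,
a unipotent $\gamma_i\in\Gamma_i$ with $\varphi_i(\gamma_i)\ne1$. A limit
point $\gamma$ of these would be a unipotent element of $\Gamma$ with
$\varphi(\gamma)\ne1$. But in characteristic $0$ unipotent elements lie in
the identity component. This proves the claim. Since $A_i$ is semistable,
it follows that $K_i$ is unramified outside $\ell$ for large $i$.

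On the decomposition group at $\ell$ we have
$\varphi_i\circ\rho_i=\varphi\circ\rho$. Let $W$ be a faithful
representation of $\pi$ over $\Q_\ell$. As a representation of $\HH$, it is
a subquotient of a sum of tensor products of $V$ and its dual. So $W$ is a
semistable representation of $\Gal(\overline\Q_\ell/\Q_\ell)$ through
$\rho$. A semistable representation with finite image is unramified. Thus
$K_i$ is unramified at $\ell$ too, and $\pi$ is trivial by Minkowski's
theorem.

\medskip
\noindent$\bullet$ {\bf The group $\HH$ contains $\SP(V,e)$.}
We extend scalars to the completion of $\overline\Q_\ell$. Being connected
and irreducible, $\HH$ is the product of a group of scalars and an
irreducible connected semisimple subgroup of $\SP(V,e)$.

In case (1), this subgroup is either $\SP_4$, or $\SL_2$ acting through
$\Sym^3$. In the latter case the weights of any cocharacter of $\HH$ on $V$
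form an arithmetic progression. But the Hodge--Tate cocharacter of $\rho$
takes values in $\HH$ (see \cite{SerreHT}), and has weights $0,0,1,1$. So
the subgroup is $\SP_4$.

In case (2), identify the Lie algebra of $\SP(V,e)$ with $\Sym^2V$. The Lie
algebra $\mathfrak h$ of $\HH$ contains $\tau-1=u^2$ for some $u\ne0$. Hence
it contains $v^2$ for every $v$ in the orbit $\Omega=\HH u$, which is an
irreducible variety spanning $V$. If $v,w\in\Omega$ and $e(v,w)\ne0$, then
$[v^2,w^2]$ is a non-zero multiple of $vw$. Such pairs form a non-empty
open subset of $\Omega\times\Omega$, which is dense. So $vw\in\mathfrak h$
for all $v,w\in\Omega$, and $\mathfrak h\supset\Sym^2V$.

\medskip
\noindent$\bullet$ {\bf Return to the sequence.}
The compact $\ell$-adic Lie group $\Gamma'$ is Zariski dense in
$\SP(V,e)$, so its Lie algebra is non-zero. This Lie algebra is stable under
$\Gamma$, hence under $\HH$, and so is the whole of $\mathfrak{sp}(V,e)$.
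Put $d=g(2g+1)$. We can therefore choose
$\gamma_1,\dots,\gamma_d\equiv1\pmod{\ell^2}$, each a finite product of
commutators of elements of $\Gamma$, whose logarithms are linearly
independent. Let $m$ be the valuation of a non-zero $d\times d$ minor of the
matrix of coordinates of these logarithms in $\End(\Lambda)$.

Approximating the entries of the commutators by elements of $\Gamma_i$, we
obtain $\gamma_{ij}\in\Gamma_i'$ with $\gamma_{ij}\to\gamma_j$. Take $i$ so
large that $\gamma_{ij}\equiv1\pmod{\ell^2}$ and that the same minor for
the elements $X_{ij}=\log\gamma_{ij}$ has valuation $m$. These elements lie
in $\mathfrak s_i=\mathfrak{sp}(V,e_i)\cap\End(\Lambda)$, which has rank
$d$. By Cramer's rule their span contains $\ell^m\mathfrak s_i$.

Let $t\ge2m+2$, and let $\gamma\in\SP(\Lambda,e_i)$ be congruent to $1$
modulo $\ell^t$. Then $\log\gamma\in\ell^t\mathfrak s_i$, so
$\log\gamma=\sum_jc_jX_{ij}$ with $c_j\in\ell^{t-m}\Z_\ell$. If
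$Y\equiv0\pmod{\ell^v}$ with $v\ge2$, then
$\exp Y\equiv1+Y\pmod{\ell^{2v-1}}$. Hence
\[
\gamma\equiv1+\sum_jc_jX_{ij}\equiv\prod_j\gamma_{ij}^{\,c_j}
\pmod{\ell^{t+1}}.
\]
The product lies in $\Gamma_i'$. Dividing by it and repeating the argument,
we see that $\gamma$ lies in the closed group $\Gamma_i'$. Thus
$s_\ell(A_i)\le2m+2$ for all large $i$, a contradiction.
\end{proof}

It remains to put the different primes together.

\begin{thm}\label{thm:semistable}
For each integer $r\ge1$ there is a constant $C_r$ such that every
semistable abelian surface $A/\Q$ with $r(A)$ dividing $r$ satisfies
$[\GSp(T):G]\le C_r$. In particular, the index is at most $C_1$ for all
semistable surfaces for which every $A[\ell]$ is absolutely irreducible.
\end{thm}

\begin{proof}
Let $S$ be the set of primes which divide $r$ or are at most $13$. By
Proposition~\ref{prop:surjective} we have $G_\ell'=\SP_4(\Z_\ell)$ for
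$\ell\notin S$. By Theorem~\ref{thm:limit}, for $\ell\in S$ the index of
$G_\ell'$ in $\SP(T_\ell)$ is bounded in terms of $r$. The group $G'$ is a
closed subgroup of $\prod_\ell G_\ell'$ which maps onto each factor. Let
$S_1\supset S$ be the set of primes dividing
$\prod_{\ell\in S}\#\GL_4(\F_\ell)$.

Let $\ell\notin S_1$, and let $N$ be the subgroup of elements of $G'$ which
are trivial at every prime other than $\ell$. This is a closed normal
subgroup of $\SP_4(\Z_\ell)$, and $\SP_4(\Z_\ell)/N$ is a quotient of the
projection of $G'$ to $\prod_{q\ne\ell}G_q'$. Suppose that $N$ is proper.
By the lifting lemma used in Proposition~\ref{prop:surjective}, its
reduction modulo $\ell$ is a proper normal subgroup of $\SP_4(\F_\ell)$,
hence central. So $\PSp_4(\F_\ell)$ is a quotient of that projection, and
is therefore a composition factor of a finite quotient of some $G_q'$ with
$q\ne\ell$. This is impossible for $q\in S$, where these quotients have
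order prime to $\ell$. It is impossible for $q\notin S$, where the only
non-abelian composition factor is $\PSp_4(\F_q)$. Hence
$N=\SP_4(\Z_\ell)$, and
\[
G'=H\times\prod_{\ell\notin S_1}\SP_4(\Z_\ell),
\]
where $H$ is the projection of $G'$ to $\prod_{\ell\in S_1}G_\ell'$.

Let $H_1\subset H$ be the subgroup of elements which are trivial modulo
each $\ell\in S_1$. Its index is at most
$b=\prod_{\ell\in S_1}\#\GL_4(\F_\ell)$. It is a closed subgroup of a product
of pro-$\ell$ groups for distinct primes $\ell$, so it is the product of its
projections, and each projection has index at most $b$ in $G_\ell'$. Thus
$[\SP(T):G']$ is bounded in terms of $r$, and the theorem follows from
\eqref{eq:index}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abrashkin}
V.~A. Abrashkin.
Galois modules of group schemes of period $p$ over the ring of Witt vectors.
{\em Izv. Akad. Nauk SSSR Ser. Mat.}, 51:691--736, 1987.

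\bibitem{ALS}
S.~Anni, P.~Lemos, and S.~Siksek.
Residual representations of semistable principally polarized abelian
varieties.
{\em Res. Number Theory}, 2, 2016.

\bibitem{BBK}
B.~S. Banwait, A.~Brumer, H.~J. Kim, Z.~Klagsbrun, J.~Mayle,
P.~Srinivasan, and I.~Vogt.
Computing nonsurjective primes associated to Galois representations of
genus $2$ curves.
In {\em LuCaNT: LMFDB, computation, and number theory}, Contemp. Math. 796,
2024.

\bibitem{BHR}
J.~N. Bray, D.~F. Holt, and C.~M. Roney-Dougal.
{\em The maximal subgroups of the low-dimensional finite classical groups}.
Cambridge University Press, 2013.

\bibitem{BK}
A.~Brumer and K.~Kramer.
Paramodular abelian varieties of odd conductor.
{\em Trans. Amer. Math. Soc.}, 366:2463--2516, 2014.

\bibitem{CT}
A.~Cadoret and A.~Tamagawa.
A uniform open image theorem for $\ell$-adic representations, I.
{\em Duke Math. J.}, 161:2605--2634, 2012.

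\bibitem{DS}
L.~Demb\'el\'e and R.~Schoof.
Finite flat group schemes over $\Z$ killed by $19$.
{\em J. Number Theory}, 2024.

\bibitem{Dieulefait}
L.~V. Dieulefait.
Explicit determination of the images of the Galois representations attached
to abelian surfaces with $\End(A)=\Z$.
{\em Experiment. Math.}, 11:503--512, 2002.

\bibitem{Faltings}
G.~Faltings.
Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern.
{\em Invent. Math.}, 73:349--366, 1983.

\bibitem{Fontaine}
J.-M. Fontaine.
Il n'y a pas de vari\'et\'e ab\'elienne sur $\Z$.
{\em Invent. Math.}, 81:515--538, 1985.

\bibitem{SGA7}
A.~Grothendieck.
Mod\`eles de N\'eron et monodromie.
Expos\'e IX in {\em SGA 7 I}, Lecture Notes in Math. 288. Springer, 1972.

\bibitem{Hall}
C.~Hall.
An open-image theorem for a general class of abelian varieties (with an
appendix by E.~Kowalski).
{\em Bull. Lond. Math. Soc.}, 43:703--711, 2011.

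\bibitem{KW}
C.~Khare and J.-P. Wintenberger.
On Serre's conjecture for $2$-dimensional mod $p$ representations of
$\Gal(\overline\Q/\Q)$.
{\em Ann. of Math. (2)}, 169:229--253, 2009.

\bibitem{Liu}
T.~Liu.
Torsion $p$-adic Galois representations and a conjecture of Fontaine.
{\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 40:633--674, 2007.

\bibitem{lmfdb}
The LMFDB Collaboration.
The L-functions and modular forms database.
\url{https://www.lmfdb.org}.

\bibitem{Lombardo}
D.~Lombardo.
Explicit surjectivity of Galois representations for abelian surfaces and
$\GL_2$-varieties.
{\em J. Algebra}, 460:26--59, 2016.

\bibitem{Mazur}
B.~Mazur.
Rational isogenies of prime degree.
{\em Invent. Math.}, 44:129--162, 1978.

\bibitem{MO}
J.-F. Mestre and J.~Oesterl\'e.
Courbes de Weil semi-stables de discriminant une puissance $m$-i\`eme.
{\em J. Reine Angew. Math.}, 400:173--184, 1989.

\bibitem{Mitchell}
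H.~H. Mitchell.
The subgroups of the quaternary abelian linear group.
{\em Trans. Amer. Math. Soc.}, 15:379--396, 1914.

\bibitem{Raynaud}
M.~Raynaud.
Sch\'emas en groupes de type $(p,\dots,p)$.
{\em Bull. Soc. Math. France}, 102:241--280, 1974.

\bibitem{Schoof}
R.~Schoof.
Abelian varieties over $\Q$ with bad reduction in one prime only.
{\em Compos. Math.}, 141:847--868, 2005.

\bibitem{Serre72}
J.-P. Serre.
Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques.
{\em Invent. Math.}, 15:259--331, 1972.

\bibitem{SerreHT}
J.-P. Serre.
Groupes alg\'ebriques associ\'es aux modules de Hodge--Tate.
{\em Ast\'erisque}, 65:155--188, 1979.

\bibitem{Serre87}
J.-P. Serre.
Sur les repr\'esentations modulaires de degr\'e $2$ de
$\Gal(\overline\Q/\Q)$.
{\em Duke Math. J.}, 54:179--230, 1987.

\bibitem{SerreIV}
J.-P. Serre.
{\em \OE uvres. Collected papers IV}, nos.~136 and 137.
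Springer, 2000.

\bibitem{SZ}
A.~Silverberg and Yu.~G. Zarhin.
Connectedness extensions for abelian varieties.
{\em Math. Z.}, 228:387--403, 1998.

\end{thebibliography}

\end{document}
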